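# Finite codimension for interval exchange maps: a problem of Marmi, Moussa and Yoccoz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, by a condition on the Rauzy–Veech algorithm, the interval exchange maps without connections whose smooth cohomological equation has finitely many obstructions. These are exactly the maps whose local $C^r$ conjugacy class has finite codimension, so that property does not depend on $r$. On one square-tiled surface of genus 3 the condition holds exactly for Diophantine slopes. On another it fails for a badly approximable slope.

## 1. Introduction

Treviño [T] proves that the cohomological equation over a typical renormalizable minimal Cantor system has finitely many obstructions. He notes that his result probably says little about interval exchanges, which motivate it. For these, the basic question is *which* maps have finitely many obstructions. Marmi, Moussa and Yoccoz posed it as follows [MMY12, §1.2, Problem 6]:

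> Let $r\ge1$. Describe exactly (in terms of the Rauzy-Veech renormalization algorithm) the set of rotation numbers such that the $C^r$ conjugacy class of $T_0$ has finite codimension in the space of $C^\infty$ generalized i.e.m.'s.

They ask whether this set depends on $r$, and add that "the answer is not known even at the level of the cohomological equation".

For rotations the answer is the Diophantine numbers (Herman, Yoccoz). In higher genus, the previous results known to me are sufficient conditions.

- Forni [F97] solved the equation in almost every direction on every translation surface.
- [MMY05] solved it for maps of Roth type, defined by a growth condition, a spectral gap and a coherence condition. See [MUY] and [FK] for extensions.
- [MMY12] proved finite codimension of the conjugacy class for restricted Roth type.
- Forni, Marmi and Matheus [FMM] allowed zero Lyapunov exponents and small Diophantine exponents. They point out that the nonlinear method works only when the linear equation loses at most two derivatives.
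- [GGY] treats analytic perturbations of bounded type maps whose cocycle is uniformly hyperbolic.

### Notation

Let $T$ be an exchange of $d\ge2$ intervals $I_\alpha=[a_\alpha,a_\alpha+\lambda_\alpha)$ of $[0,1)$, with $Tx=x+w_\alpha$ on $I_\alpha$. We always assume that $T$ has no connections. Write
$$C^k=C^k([0,1]),\qquad \mathcal C^k=\prod_\alpha C^k(\overline{I_\alpha}),\qquad \delta u=u\circ T-u,\qquad D=d/dx .$$
Identify the space $\mathcal P\subset\mathcal C^\infty$ of piecewise polynomials with $\mathbb R[x]^d$, measuring $x$ from the left end of each interval.

Rauzy–Veech induction produces the first return maps $T_n$ to intervals $I^n=[0,\ell_n)$, with subintervals $I^n_\alpha$, lengths $\lambda^n_\alpha$ and translations $w^n_\alpha$. If step $n$ has winner $\beta$ and loser $\alpha$, put
$$B_n(z)=\bigl(\mathrm{Id}+e^{z\lambda^n_\beta}E_{\alpha\beta}\bigr)B_{n-1}(z),\qquad B_0=\mathrm{Id},$$
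where $E_{\alpha\beta}$ is the elementary matrix. Then $B_n(0)$ is the usual Rauzy–Veech matrix. When $T$ is uniquely ergodic, the rotation number determines all these data.

Let $\mathcal G^k$ be the Banach manifold of $C^k$ generalized interval exchanges with the combinatorics of $T$.

**Definition.** The $C^r$ conjugacy class of $T$ has *finite codimension* if, for some $k\ge2$, there are a $C^1$ submanifold $\mathcal M\ni T$ of finite codimension in $\mathcal G^k$ and a $C^1$ map $g\mapsto h_g$ from $\mathcal M$ to the $C^r$ diffeomorphisms, with $h_T=\mathrm{id}$ and $g\circ h_g=h_g\circ T$.

This is the local notion supplied by linearization theorems. Families of conjugate maps with no control on the conjugacies are not considered here.

### Results

**Theorem A.** *The following are equivalent.*

1. *The $C^r$ conjugacy class of $T$ has finite codimension for some $r\ge1$.*
2. *It has finite codimension for every $r\ge1$.*
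3. *The space $\mathcal C^\infty\cap\delta L^\infty$ has finite codimension in $\mathcal C^\infty$.*
4. *The space $\delta C^\infty$ is closed in $\mathcal C^\infty$ (stability in Katok's sense).*
5. *There are $k$ and $K$ such that, for each letter $\beta$, some vector $\chi=x^ke_\beta+(\text{terms of lower degree})\in\mathbb R[x]^d$ satisfies*
$$|(B_n(D)\chi)_\alpha(x)|\le K|w^n_\alpha|\qquad\text{for all }n,\ \alpha\text{ and }0\le x\le\lambda^n_\alpha .$$

*If these hold, there is $m$ with the following property. For $r\ge2m$ and $k\ge r+m+4$, the maps near $T$ in $\mathcal G^k$ that are conjugate to $T$ by a diffeomorphism $C^r$-close to the identity form a $C^1$ submanifold of finite codimension.*

Condition (5) concerns the stable space of a finite-dimensional cocycle, the $k$-jet of $B_n(z)$ at $0$. It can be decided in examples.

For a connected square-tiled surface $O$ and an irrational $\theta>0$, let $T_{O,\theta}$ be the first return map of the flow of slope $\theta$ to the descending diagonal of one square. An interval exchange has *bounded type* if the continuity intervals of $T^n$ have length at least $c/n$. Equivalently, the accelerated matrices of [MMY05] are bounded [KM].

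**Theorem B.**

*(i) Let $O$ be the Eierlegende Wollmilchsau, which has eight squares and genus 3. Then $T_{O,\theta}$ satisfies (1)–(5) if and only if $\theta$ is Diophantine.*

*(ii) There are a surface $O$ with six squares and genus 3, and a badly approximable $\theta$, for which (1)–(5) fail. Here $T_{O,\theta}$ is an exchange of seven intervals of bounded type. Among the smooth functions on $O$ supported away from the cone points, those with bounded ergodic integrals have infinite codimension.*

By (i), arbitrarily large Diophantine exponents are compatible with finite codimension in higher genus. By (ii), even bounded type does not imply it. In particular, coherence cannot be dropped from [MMY05], and Forni's theorem does not extend to all badly approximable directions.

The criterion also gives a sufficient condition on the ordinary matrices, with no spectral gap assumption.

**Proposition C.** *Let $n_j$ be the first $n$ with $\ell_n\le2^{-j}$, and let $A_j=B_{n_j}(0)$. Suppose there are a basis $(v_i)$ with dual basis $(v_i^*)$, real numbers $b_i$, and $0\le\sigma<1/2$ such that*
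$$A_jv_i=O(2^{jb_i}),\qquad v_i^*A_j^{-1}=O(2^{j(\sigma-b_i)}).$$
*Then (1)–(5) hold.*

**Sources of the methods.** Treviño reduces his problem to locally constant functions. We reduce to piecewise polynomials, which appear as corrections in [MMY05, MMY12, FK]. The matrices $B_n(z)$ are relatives of the Bufetov–Solomyak spectral cocycle [BS]. Section 5 extends Herman's Schwarzian derivative trick [H] to any finite loss of derivatives. It is a local substitute for the paradifferential method of [AS, F25].

## 2. Polynomial data

We use these standard facts [MMY05, §1].

- $T$ is minimal and $\ell_n\to0$.
- If $h^n_\alpha$ is the return time of $I^n_\alpha$, the floors $T^iI^n_\alpha$, $0\le i<h^n_\alpha$, are disjoint, and each lies in one $I_\beta$.
- $T_n$ maps $I^n\setminus I^{n+1}$ into $I^{n+1}$.

Let $S_nf$ be the sum of $f$ along the first return to $I^n$. Step $n$ adds to the loser's sum the winner's sum at offset $\lambda^n_\beta$. Hence $S_n=B_n(D)$ on $\mathcal P$.

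Put $W^s=W^{s,\infty}(0,1)$ and $E_s=\mathcal P\cap\delta W^s$, so that $W^0=L^\infty$. If $\chi=\delta u\in E_s$, then $\delta(\int_0^xu)\in E_{s+1}$ is a primitive of $\chi$. So $D^{-1}E_s$ is the sum of $E_{s+1}$ and the piecewise constants. The nonzero piecewise constant $\delta x$ lies in $E_{s+1}$. Therefore, with codimensions taken in $\mathcal P$,
$$\operatorname{codim}E_{s+1}\le\operatorname{codim}E_s+d-1.\tag{2.1}$$

**Lemma 1.** *Condition (5) is equivalent to*

**(P)** *$E_0$ has finite codimension in $\mathcal P$.*

*Proof.* Assume (P). By (2.1), $E_1$ contains a nonzero element of $\mathbb R[x]e_\beta$ for each $\beta$. Taking primitives and rescaling, we get elements $\chi=\delta u\in E_1$ with leading terms $x^ke_\beta$, for a common $k$. They satisfy
$$|S_n\chi|=|u\circ T_n-u|\le\operatorname{Lip}(u)\,|w^n_\alpha|\quad\text{on }I^n_\alpha .$$

Conversely, let $\chi$ be as in (5). For $x\in[0,1)$, let $x_n=T^{r_n}x$, $r_n\ge0$, be its first visit to $I^n$. Put
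$$u_n(x)=-\sum_{0\le i<r_n}\chi(T^ix).\tag{2.2}$$
Then $\delta u_n=\chi$ outside $I^n$. Either $x_{n+1}=x_n$, or $x_{n+1}=T_nx_n<x_n$. In both cases
$$|u_{n+1}(x)-u_n(x)|\le K(x_n-x_{n+1}).$$
So $u_n$ converges uniformly to a bounded function, and $\chi\in E_0$. Taking primitives, every leading term of degree at least $k$ occurs in $E_0$. ∎

*Proof of Proposition C.* The matrices $Z_j=A_{j+1}A_j^{-1}$ are $O(2^{j\sigma})$. Fix $\varepsilon>0$ with $\gamma=1-2\sigma-\varepsilon>0$.

Any recurrence $y_{j+1}=Z_jy_j+O(2^{jb})$ has a solution that is $O(2^{j(b+\sigma+\varepsilon)})$. To find it, sum the increments of $v_i^*A_j^{-1}y_j$ from infinity if $b+\sigma<b_i$, and from zero otherwise.

The entries of $B_{n_{j+1}}(z)B_{n_j}(z)^{-1}$ are sums of $O(2^{j\sigma})$ exponentials $e^{tz}$ with $0\le t\le2^{-j}$. So for $\chi$ of degree $k$, the coefficient $y_j^s$ of $x^s$ in $S_{n_j}\chi$ obeys
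$$y^s_{j+1}=Z_jy^s_j+\sum_{i>s}O(2^{j(\sigma-i+s)})\,y^i_j .$$
Prescribe the leading coefficient, and let $b=\max b_i$. By descending induction, the other coefficients can be chosen so that $y^s_j=O(2^{j(b-(k-s)\gamma)})$. Then $\|S_{n_j}\chi\|_\infty=O(2^{j(b-k\gamma)})$.

In (2.2) this gives $u_{n_{j+1}}-u_{n_j}=O(2^{j(\sigma+b-k\gamma)})$, which is summable for large $k$. Hence (P) holds. ∎

## 3. From polynomials to smooth functions

**Proposition 2.** *If (P) holds, there are $m\ge1$ and a finite-dimensional $F\subset\mathcal P$ with $\mathcal C^m\subset\delta C^0+F$.*

Clearly (3) implies (P). So this proposition gives the equivalence of (3), (5) and (P). The proof has five steps.

### Step 1. A small divisor bound

By Lemma 1 there are $k$ and $\chi=\delta v\in E_0$ with $D^k\chi=1$. Fix $n,\alpha$ and write $\lambda,w,h$ for $\lambda^n_\alpha,w^n_\alpha,h^n_\alpha$. Rescale a fixed nonnegative bump function to a function $b$ supported inside $I^n_\alpha$. Put $u=\sum_{0\le i<h}b\circ T^{-i}$. Integrating by parts and telescoping,
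$$c\lambda\le\int u=\Bigl|\int\delta v\,D^ku\Bigr|=\Bigl|\int v\,\bigl(D^kb(\cdot-w)-D^kb\bigr)\Bigr|\le C|w|\lambda^{-k}.$$
Therefore
$$|w^n_\alpha|\ge c\,(\lambda^n_\alpha)^{k+1}\quad\text{for all }n,\alpha.\tag{3.1}$$

### Step 2. Hitting times

Let $\Sigma$ be the set of endpoints of the $I_\alpha$, and let $\tau=k+3$.

*Claim.* For small $\varepsilon$, every orbit segment $x_0,\dots,x_N$ with $N\ge\varepsilon^{-\tau}$ contains a point at distance less than $\varepsilon$ from $\Sigma$.

Suppose not. Let $j$ be the first index such that $|x_j-x_i|<\varepsilon$ for some $i<j$. Then $j\le1/\varepsilon$. Put $q=j-i$ and $s=x_j-x_i$.

The open $\varepsilon$-neighbourhood of each $x_l$ lies in one $I_\alpha$. So $x_{l+q}=x_l+s$ for $i\le l\le N-q$. The orbit stays in $[0,1)$, which forces
$$|s|\le2\varepsilon^{\tau-1}<\varepsilon/8 .$$

The points $x_i,\dots,x_{j-1}$ are $\varepsilon$-separated. Let $y$ be the smallest. Then $T^ly\ge y+7\varepsilon/8$ for $0<l<q$, and $T^qy=y+s$. The $\varepsilon$-neighbourhood of $y$ moves rigidly during these $q$ steps.

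Let $n$ be the first index with $\ell_n\le y+\varepsilon/4$. The point $y'=y+\varepsilon/8$ lies in $I^{n-1}$. It returns there by time $q$, and stays to the right of $y$ up to that time. One of $y'$ and $T_{n-1}y'$ lies in $I^n$, so $\ell_n>y$.

Thus every point of $[y-\varepsilon/4,y-\varepsilon/8]$ lies in $I^n$ and first returns at time $q$, translated by $s$. So some $\alpha$ has $w^n_\alpha=s$ and $\lambda^n_\alpha\ge\varepsilon/(8d)$. For small $\varepsilon$ this contradicts (3.1), and the claim follows.

For Lipschitz $u$ and small $\varepsilon$ we deduce
$$\operatorname{osc}u\le C\bigl(\varepsilon^{-\tau}\|\delta u\|_\infty+\varepsilon\operatorname{Lip}u\bigr).\tag{3.2}$$
Indeed, every value of $u$ is within $\lceil\varepsilon^{-\tau}\rceil\|\delta u\|_\infty+\varepsilon\operatorname{Lip}u$ of the finite set $u(\Sigma)$, and the range of $u$ is an interval.

### Step 3. Approximate solutions

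Now let $k\ge1$ be arbitrary and $f\in\mathcal C^k$. For small $\varepsilon$ we construct a decomposition $f=\chi_\varepsilon+\delta u_\varepsilon+g_\varepsilon$, with $\chi_\varepsilon\in\mathcal P$ of degree less than $k$, such that
$$\|\chi_\varepsilon\|_\infty+\|u_\varepsilon\|_{C^{k-1}}=O(\varepsilon^{-\tau}),\qquad\|g_\varepsilon\|_{\mathcal C^j}=O(\varepsilon^{k-1-j})\quad(j<k).\tag{3.3}$$

Let $f_i$ be the restriction of $D^kf$ to the points that first enter the $\varepsilon$-neighbourhood of $\Sigma$ at time $i\ge0$. Then
$$D^kf=\delta v+\psi,\qquad v=\sum_i\sum_{l=1}^{i}f_i\circ T^{-l},\qquad\psi=\sum_if_i\circ T^{-i}.$$
By Step 2, $\|v\|_{L^1}=O(\varepsilon^{-\tau})$. Also $\|\psi\|_{L^1}=O(1)$, and $\psi$ is supported within $\varepsilon$ of $\Sigma$.

Let $u_\varepsilon$ be the $k$-fold primitive of $v$ starting from $0$. On each $I_\alpha$, let $g_\varepsilon$ be the $k$-fold primitive of $\psi$ starting from the midpoint. The remainder $\chi_\varepsilon$ has zero $k$-th derivative on each $I_\alpha$, and (3.3) follows.

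### Step 4. Almost all algebraic obstructions are distributions

Let $c_0=\operatorname{codim}E_0$. Let $V_s$ be the annihilator of $E_s$ in the algebraic dual of $\mathcal P$. By (2.1),
$$\dim V_s\le s(d-1)+c_0 .$$
For $s\ge1$, let $\mathcal D_s\subset V_s$ consist of the restrictions to $\mathcal P$ of bounded functionals on $\prod_\alpha W^{s,\infty}(I_\alpha)$ that vanish on $\delta W^s$. We claim that
$$\dim\mathcal D_s\ge s(d-1)-c_0.\tag{3.4}$$

Consider the $sd$-dimensional space of functionals $J(f)=\sum_{\alpha,\,j<s}c_{\alpha j}D^jf(a_\alpha^+)$. Impose the $s-1$ conditions $J(\delta x^j)=0$ for $1\le j<s$. For $u\in W^s$, Taylor's formula at $0$ then gives
$$J(\delta u)=\int(p_1-p_0)\,D^su,\qquad p_i(t)=\sum_{\alpha,j}c_{\alpha j}\frac{(T^ia_\alpha-t)_+^{s-1-j}}{(s-1-j)!}.$$

Both $p_0$ and $p_1\circ T$ belong to $\mathcal P$. Impose at most $c_0$ further conditions so that $p_1\circ T-p_0\in E_0$. Then $p_1-p_0=\delta v$ for some bounded $v$. Since $T$ preserves Lebesgue measure,
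$$J(\delta u)=-\int(v\circ T)\,D^s\delta u .$$
So $f\mapsto J(f)+\int(v\circ T)D^sf$ defines an element of $\mathcal D_s$. Its values on polynomials of degree less than $s$ determine $J$. This proves (3.4).

Thus $\dim V_s/\mathcal D_s\le2c_0$ for every $s$. Both families increase with $s$. Composition with $D$ maps $V_s$ into $V_{s+1}$ and $\mathcal D_s$ into $\mathcal D_{s+1}$.

Let $(\Lambda_i)$ be a basis of $V_1$. For each $i$, the functionals $\Lambda_i\circ D^j$, $0\le j\le2c_0$, are linearly dependent modulo $\mathcal D_{2c_0+1}$. Multiply together the polynomials expressing these dependences. We obtain a nonzero polynomial $p$, an integer $s>\deg p$, and bounded functionals $\mu_i$ on $\prod_\alpha W^{s,\infty}(I_\alpha)$ such that
$$\mu_i(\delta W^s)=0,\qquad\mu_i(\chi)=\Lambda_i(p(D)\chi)\quad\text{for }\chi\in\mathcal P.$$

### Step 5. Convergence

Put $M=\tau(\tau+1)+1$ and $k=s+1+M$. Let $f\in\mathcal C^k$ satisfy $\mu_i(f)=0$ for all $i$. By (3.3),
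$$\Lambda_i(p(D)\chi_\varepsilon)=-\mu_i(g_\varepsilon)=O(\varepsilon^M).$$
The polynomials of degree less than $k$ form a fixed finite-dimensional space. In it, the common kernel of the $\Lambda_i$ consists of Lipschitz coboundaries. So $p(D)\chi_\varepsilon$ is within $O(\varepsilon^M)$ of the coboundary of a function with Lipschitz constant $O(\varepsilon^{-\tau})$.

Adding $p(D)u_\varepsilon$ and a constant to that function, we get $U_\varepsilon$ with
$$\|p(D)f-\delta U_\varepsilon\|_\infty=O(\varepsilon^M),\qquad\operatorname{Lip}U_\varepsilon=O(\varepsilon^{-\tau}),\qquad U_\varepsilon(0)=0 .$$
Apply (3.2) at scale $\varepsilon^{\tau+1}$ to $U_\varepsilon-U_{\varepsilon/2}$. It gives $\|U_\varepsilon-U_{\varepsilon/2}\|_\infty=O(\varepsilon)$. Hence $U_{2^{-j}}$ converges uniformly, and $p(D)f\in\delta C^0$.

Finally, $p(D)$ maps $\mathcal C^k$ onto $\mathcal C^m$, where $m=k-\deg p$. By density of $\mathcal P$, the common kernel of the $\mu_i$ in $\mathcal C^k$ has a finite-dimensional complement inside $\mathcal P$. This proves Proposition 2. ∎

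## 4. Closed range

**(3) implies (4).** Shrink $F$ so that $F\cap\delta C^0=0$. Give $\mathcal Y=\delta C^0\oplus F$ the norm $\|\delta u+\chi\|=\operatorname{osc}u+\|\chi\|_\infty$. This is well defined by minimality, and $\mathcal Y$ is a Banach space. By the closed graph theorem,
$$\text{the inclusion }\mathcal C^m\subset\mathcal Y\text{ is bounded.}\tag{4.1}$$
In particular, $\operatorname{osc}D^ju\le C\|\delta u\|_{\mathcal C^{m+j}}$ for all $j$ and all smooth $u$. For $j\ge1$, the mean of $D^ju$ is bounded by $\operatorname{osc}D^{j-1}u$. So if $\delta u_n$ converges in $\mathcal C^\infty$ and $u_n(0)=0$, then $u_n$ converges in $C^\infty$.

**(4) implies (3).** The open mapping theorem gives $k\ge1$ such that, for all smooth $u$,
$$\operatorname{osc}u\le C\Bigl(\sum_{\alpha,\,j<k}|D^j\delta u(a_\alpha^+)|+\|D^k\delta u\|_{L^1}\Bigr).$$
Let $f\in\mathcal C^\infty$ satisfy $\int D^kf=0$. By Hahn–Banach there are $v\in L^\infty$ and a functional $J$ of the endpoint jets such that, for all smooth $u$,
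$$\int u\,D^kf=J(\delta u)+\int v\,D^k\delta u .$$
Take $u$ supported away from the points $a_\alpha$, $Ta_\alpha$ and $1$. It follows that $f-(-1)^k(v\circ T^{-1}-v)$ is a polynomial of degree less than $k$ between consecutive such points. These functions form a finite-dimensional space, so (3) holds. ∎

## 5. The nonlinear problem

### A higher Schwarzian derivative

For $r\ge2m$ and $Dh>0$, define
$$Q(h)=\sum_{i=0}^{m-1}\binom ri D^i\Bigl(\frac1{Dh}\Bigr)D^{r-i}h,\qquad G(g,h)=Q(g\circ h)-Q(h).$$

**Lemma 3.** *$G(g,h)$ is a smooth function of $(D^jg)\circ h$ for $1\le j\le r$, and of $D^jh$ for $1\le j\le r-m$ only.*

*Proof.* By the chain rule, $G$ is a universal smooth function of $(D^jg)\circ h$ and $D^jh$ for $1\le j\le r$. Take $g$ and $h$ smooth, and vary $h$ in a direction $\eta$. Since $m\le r-m$, Leibniz's rule gives
$$dQ(h)\eta=D^r(\eta/Dh)+(\text{terms of order at most }r-m\text{ in }\eta).$$
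The corresponding variation of $g\circ h$ is $\tilde\eta=(Dg\circ h)\eta$, and $\tilde\eta/D(g\circ h)=\eta/Dh$. So the variation of $G$ has order at most $r-m$ in $\eta$. Its coefficient of $D^j\eta$ is $\partial G/\partial(D^jh)$, which therefore vanishes for $j>r-m$. ∎

### (3) implies (2) and the last assertion of Theorem A

Take $m$ from Proposition 2, $r\ge2m$ and $k\ge r+m+4$. We use the standard fact that composition $C^{j+2}\times C^j\to C^j$ is of class $C^1$.

Describe a piecewise $C^k$ map near $T$ by its break points $0=t_0<\dots<t_d=1$ and its branches, affinely reparametrized by the $\overline{I_\alpha}$. This gives an open set in $\mathcal E=\mathbb R^{d-1}\times\mathcal C^k$. In it, $\mathcal G^k$ is cut out by finitely many affine conditions. Let $t_i^0$ be the break points of $T$.

Using a bounded linear extension operator for the difference from $T$, extend each branch $g_\alpha$ to a fixed neighbourhood of $\overline{I_\alpha}$. As an element of $C^{k-2}$, it is a $C^1$ function on $\mathcal E$.

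For $g$ near $T$ in $\mathcal E$ and $h$ near the identity in $C^r$, set
$$\mathcal F(g,h)=\Bigl(\delta Q(h)-G(g,h);\ \ \bigl(D^j(h\circ T-g\circ h)(a_\alpha^+)\bigr)_{\alpha,\,0\le j<r};\ \ \bigl(h(t^0_i)-t_i\bigr)_{0\le i\le d}\Bigr).$$
On $I_\alpha$ we always use the branch $g_\alpha$. By Lemma 3, $G$ is a $C^1$ map into $\mathcal C^m$. By (4.1), $\mathcal F$ is then a $C^1$ map into $\mathcal Y\times\mathbb R^{rd+d+1}$. No derivatives are lost.

The first component of $\mathcal F$ equals $Q(h\circ T)-Q(g\circ h)$. The equation $Q(y)=\psi$ is an ordinary differential equation of order $r$, whose solutions are determined by their initial $(r-1)$-jets. So $\mathcal F(g,h)=0$ exactly when $h$ conjugates $T$ to $g$. In that case $g\in\mathcal G^k$ automatically.

Use the variations $\dot t$ of the break points and $\varphi\in\mathcal C^k$ of the branches as coordinates on the tangent space at $T$. Since $G(T,h)=0$ for all $h$, the derivative of $\mathcal F$ at $(T,\mathrm{id})$ is
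$$(\dot t,\varphi,\eta)\mapsto\bigl(D^r(\delta\eta-\varphi);\ D^j(\delta\eta-\varphi)(a_\alpha^+);\ \eta(t_i^0)-\dot t_i\bigr),\qquad\dot t_0=\dot t_d=0.$$

This map is onto, even with $\varphi$ restricted to $\mathcal P$. Given a target with first component $\delta\psi+\chi\in\mathcal Y$:

- solve $D^r\eta=\psi$ with the required values at $0$ and $1$;
- solve $D^r\varphi=-\chi$ with the required jets;
- choose the interior $\dot t_i$.

The partial derivative in $\eta$ is injective, because $\delta\eta=0$ and $\eta(0)=0$ force $\eta=0$. Its range has finite codimension, because it projects onto $\delta C^0$.

So there is a finite-dimensional space $\mathcal E_1$ of polynomial directions such that the derivative is an isomorphism from $\mathcal E_1\times C^r$ onto the target. Let $\mathcal E_0$ be a closed complement of $\mathcal E_1$. By the implicit function theorem, $\mathcal F^{-1}(0)$ is locally the graph of a $C^1$ map $\mathcal E_0\to\mathcal E_1\times C^r$.

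This proves the last assertion of Theorem A. The same manifold gives (2) for smaller $r$. Since $\mathcal E_1$ consists of polynomial directions, the smooth elements of the manifold form a graph of the same codimension among $C^\infty$ maps.

### (1) implies (3)

Differentiate $g\circ h_g=h_g\circ T$ at $g=T$, along a tangent vector $(0,\varphi)$ of $\mathcal M$. This gives $\varphi=\delta\eta$ with $\eta$ continuous. Such $\varphi$ fill a subspace of finite codimension in $\mathcal C^\infty$.

As (2) trivially implies (1), Theorem A is proved. ∎

## 6. Square-tiled surfaces

### 6.1. Setup

Let $\mathcal S$ be the set of squares. Write $ga$ and $gb$ for the right and upper neighbours of $g\in\mathcal S$. Choose $w_a>0>w_b$ with $\theta=w_a/|w_b|$. The return map to the union of the descending diagonals acts on $[w_b,w_a)\times\mathcal S$ by
$$\Phi(x,g)=\begin{cases}(x+w_a,\,ga),&x<0,\\(x+w_b,\,gb),&x\ge0.\end{cases}$$
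It covers an irrational rotation, and it is minimal because the flow has no saddle connections. The map $T=T_{O,\theta}$ is induced by $\Phi$ on one sheet, with bounded return times.

The singularities of $T$ are the first backward visits to that sheet of the points $(0,g)$. So $d=|\mathcal S|+1$. They lie over the backward orbit of $0$, while those of $T^{-1}$ lie over its strictly forward orbit. Hence $T$ has no connections. The singularities of $T^n$ lie over a rotation orbit segment of length $O(n)$. Hence $T$ has bounded type if $\theta$ is badly approximable.

A *polynomial datum* for $\Phi$ is a pair of polynomials $c(a),c(b)$ with values in $\mathbb C^{\mathcal S}$, used on $x<0$ and $x\ge0$ respectively.

Property (P) for $T$ holds exactly when bounded coboundaries have finite codimension among these data. Indeed, summing along first returns gives an injective map of the complexified quotient spaces. It is also onto. To see this, extend a piecewise polynomial for $T$ by zero. Then move each break forward along its orbit to $x=0$, by subtracting coboundaries of truncated polynomials.

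We use the usual crossed homomorphism formalism of Fox calculus. For a word $u$ in $a,b$, let $w_u$ be its total translation, and put
$$(\rho(u)\phi)(g)=\phi(gu),\qquad\hat u=\rho(u)e^{w_uD}.$$
Extend $c$ to words by $c(uv)=c(u)+\hat u\,c(v)$. Then $c(u)$ is the Birkhoff sum along the itinerary $u$. A polynomial $\pi$ gives the coboundary $c(u)=(1-\hat u)\pi$.

The Euclidean algorithm replaces $b$ by $ba$, or $a$ by $ab$, keeping $w_a>0>w_b$. At each stage, the current words are the return itineraries to the current interval $[w_b,w_a)$.

### 6.2. Proof of Theorem B(i)

Here $\mathcal S$ is the quaternion group, with $a=\mathbf i$ and $b=\mathbf j$. The representation $\rho$ splits into four characters with values $\pm1$ and two copies of the two-dimensional representation.

If (P) holds, the trivial character gives (P) for the rotation. For a rotation, (3.1) is the Diophantine condition.

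Conversely, let $\theta$ be Diophantine. For a character $\rho$, extend functions to $\mathbb R$ by $f(x+w_a-w_b)=\rho(ab)f(x)$. The equation becomes $\rho(a)u(x+w_a)-u(x)=f(x)$. Finitely many linear conditions give $f$ any prescribed finite smoothness and zero mean. Fourier series then give a bounded solution.

Now take the two-dimensional representation. Group the Euclidean steps as $u_{n+1}=u_{n-1}u_n^{m_n}$, with $\{u_0,u_1\}=\{a,b\}$ and $w_n=w_{u_n}$ decreasing in absolute value. Consecutive words generate the group, so each $\rho(u_n)$ has eigenvalues $\pm i$. Thus $1-\rho(u_n)$ is $\sqrt2$ times a unitary matrix.

Put $\pi_n=(1-\hat u_n)^{-1}c(u_n)$ and $v_n=\pi_n-\pi_{n-1}$. After subtracting the coboundary of $\pi_n$, we have $c(u_n)=0$ and $c(u_{n+1})=c(u_{n-1})$. Hence
$$v_{n+1}=-(1-\hat u_{n+1})^{-1}(1-\hat u_{n-1})v_n=\Bigl(U_n+\sum_{j\ge1}O_j(|w_{n-1}|^j)D^j\Bigr)v_n,$$
with $U_n$ unitary.

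Prescribe a degree $k$ and the leading coefficient of $v_1$. Solve for the lower coefficients in descending order, summing from $n=\infty$ and using $|w_{n+2}|\le|w_n|/2$. The coefficient of $x^j$ in $v_n$ is then $O(|w_{n-1}|^{k-j})$.

Choose $\pi_0$ of degree less than $k$ so that the coefficients of $\pi_n$ of degree less than $k$ tend to zero. Then $c(u_{n-1})$ and $c(u_n)$ are $O(n|w_{n-1}|^k)$ for $|x|\le|w_{n-1}|$. For large $k$, the Diophantine condition gives $\sum_n n\,m_n|w_{n-1}|^k<\infty$. So the construction (2.2) yields a bounded solution.

Together with the coboundaries $\pi_0=\pi_1$, these data realize every leading coefficient in every large degree. This proves (P). ∎

### 6.3. Proof of Theorem B(ii)

We construct renormalization paths along which the ordinary cocycle grows and then cancels exactly, while its derivative in $z$ does not cancel. Each such excursion raises the order of the obstructions by one.

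**The surface.** Take $\mathcal S=\mathbb Z/6$, $a=(01)(23)(45)$ and $b:g\mapsto g+1$. The commutator consists of two 3-cycles, so the genus is 3.

Let $\omega=e^{2\pi i/3}$. The functions with $\phi(g+2)=\omega^2\phi(g)$ form an invariant plane, and we use only data with values in it. In the coordinates $(\phi(0),\phi(1))$, put $e_1=(1,1)$ and $e_2=(-\omega,-\omega^2)$. The involutions $s=\rho(a)$ and $t=\omega^{-1}\rho(b)$ satisfy
$$se_1=e_1,\quad se_2=e_1-e_2,\qquad te_2=e_2,\quad te_1=e_2-e_1.$$

We use only the moves $L:b\mapsto ba^2$ and $R:a\mapsto ab^2$. At every stage
$$\hat a=Xs,\quad\hat b=Yt,\qquad X=\omega^{j_a}e^{w_aD},\quad Y=\omega^{j_b}e^{w_bD}.$$
We call $(j_a,j_b)\in\{0,\pm1\}^2$ the *state*; initially it is $(0,1)$. We call $\ell=w_a-w_b$ the *length*. The move $L$ replaces $Y$ by $Y'=X^2Y$, and $R$ replaces $X$ by $XY^2$.

**A two-dimensional cocycle.** The operators $1+X$ and $1+Y$ are invertible on polynomials. So there is a unique polynomial coboundary whose addition puts $c$ in the form
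$$c(a)=Ae_1,\qquad c(b)=Be_2 .$$
Set $p=(1+Y)A$ and $q=(1+X)B$.

Under $L$ we have $c(ba^2)=Be_2+Y(1+X)A\,(e_2-e_1)$. Adding the coboundary of $Y(1+X)(1+Y')^{-1}Ae_1$ restores the normal form. The result is
$$(p,q)\mapsto(p,\,q+gp),\qquad g=\frac{(1+X)^2Y}{(1+Y)(1+Y')}.\tag{6.1}$$
Symmetrically, $R$ acts by $(p,q)\mapsto(p+gq,\,q)$, with $X$ and $Y$ exchanged in $g$.

Write $D=2i\sqrt3\,\xi$, and let a dot denote $d/d\xi$ at $0$. Put
$$\vartheta(X)=\frac{X-1}{i\sqrt3\,(X+1)}=j_a+(1+3j_a^2)\,w_a\,\xi+O(\xi^2).$$
Consider a run $L^n$ taking $Y$ to $Y'$ and $w_b$ to $w_b'$. Summing (6.1), its total coefficient $g$ satisfies
$$g=\frac{\vartheta(Y')-\vartheta(Y)}{2\vartheta(X)}\qquad\text{if }j_a\ne0,\tag{6.2}$$
$$g(0)=4n,\quad\dot g=12n\,(w_b+w_b')\qquad\text{in state }(0,1).\tag{6.3}$$
The symmetric formulas hold for $R^n$.

Words in $L,R$ are read from left to right in time. A word $W$ acts on the column $(p,q)$ by a matrix series $W(\xi)$ of determinant 1. Its coefficient of $\xi^j$ is a homogeneous polynomial of degree $j$ in the initial vector $(w_a,w_b)$. Unless stated otherwise, the initial length is 1. All estimates below are uniform over the initial vectors whose Euclidean algorithm begins with the given word.

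Put
$$J=RLR^2L^2,\qquad\bar J=LRL^2R^2,\qquad Z=RLR^2LR.$$
The word $J$ leads from state $(0,1)$ to $(1,0)$, the word $\bar J$ leads back, and $Z$ is a loop at $(0,1)$. By (6.2),
$$J(0)=\bar J(0)^{-1}=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad Z_0:=Z(0)=\begin{pmatrix}-1/2&-3/4\\1&-1/2\end{pmatrix}.$$
The matrix $Z_0$ has order 3 and no real eigenvector. By (6.3), the loop
$$V_n=L^nJR^n\bar J$$
satisfies $V_n(0)=\mathrm{Id}$.

**Lemma 4.** *If $v=(p_0,q_0)$ and $p_0\ne0$, then $|\det(v,\dot V_nv)|\to\infty$ as $n\to\infty$.*

*Proof.* By the product rule, the determinant is the sum of $\dot gp^2$ over the $L$-runs minus the sum of $\dot gq^2$ over the $R$-runs. Here $(p,q)$ follows the orbit of $v$ at $\xi=0$.

Normalize temporarily so that $w_a=1$ at the end of $J$. Since $R^n$ follows, $w_b=O(1/n)$ there. Formulas (6.2) and (6.3) give the following table. Entries are correct up to $O(1/n)$, except the first $\dot g$, whose error is $O(n)$.

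| Run | $L^n$ | $R$ | $L$ | $R^2$ | $L^2$ |
|---|---|---|---|---|---|
| State after | $(0,1)$ | $(-1,1)$ | $(-1,-1)$ | $(1,-1)$ | $(1,0)$ |
| $(w_a,w_b)$ after | $(93,-38)$ | $(17,-38)$ | $(17,-4)$ | $(1,-4)$ | $(1,0)$ |
| $g(0)$ | $4n$ | $-1/2$ | $1$ | $-1$ | $1/2$ |
| $(p,q)/(4np_0)$ after | $(0,1)$ | $(-\frac12,1)$ | $(-\frac12,\frac12)$ | $(-1,\frac12)$ | $(-1,0)$ |
| $\dot g$ | $-2232n^2$ | $-177/2$ | $0$ | $48$ | $6$ |
| Contribution$/(4np_0)^2$ | $-279/2$ | $177/2$ | $0$ | $-12$ | $6$ |

During $R^n$ we have $q=p_0$ and $\dot g=O(n)$. The word $\bar J$ contributes $O(1)$. The total is therefore $-57(4np_0)^2+O(n)$. To restore the normalization we divide by the initial length, which is $O(n)$. ∎

**Amplification with bounded runs.** Consider the loops
$$P=L^{n_0}Z,\qquad\bar P=ZZJR^{n_0}\bar J .$$
Then $\bar P(0)=P(0)^{-1}$ and $\operatorname{tr}P(0)=-1-3n_0$. So $P(0)$ has a real eigenvalue $\mu$ with $|\mu|\ge3n_0$.

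Along $P$, the length is multiplied by a factor $\kappa\in[c/n_0,\,1/3]$, where $c>0$ is absolute. Fix $n_0$ so large that always $\kappa\mu^2\ge2$.

Let $e_+,e_-$ be real eigenvectors of $P(0)$ for $\mu,\mu^{-1}$. Define $N$ by $Ne_+=e_-$ and $Ne_-=0$. The first coordinate of $e_+$ is nonzero, because $(0,1)$ is not an eigenvector of $P(0)$.

**Lemma 5.** *For a fixed sufficiently large $n$, the loops $W_m=P^mV_n\bar P^m$ satisfy*
$$W_m(\xi)=\mathrm{Id}+\bigl(\nu_mN+O(1)\bigr)\xi+\sum_{j\ge2}O_j(|\nu_m|)\,\xi^j,\qquad2^m\le|\nu_m|\le C\mu^{2m}.$$

*Proof.* Consider the nested subwords $W_i$, $i\le m$, each with its induced initial vector rescaled to length 1. Then
$$W_{i+1}(\xi)=\bar P(\kappa_i'\xi)\,W_i(\kappa_i\xi)\,P(\xi),$$
where $\kappa_i$ is as above and $0<\kappa_i'\le1$. Let $c_j(i)$ be the coefficient of $\xi^j$ in $W_i$. Then $c_0(i)=\mathrm{Id}$ and
$$c_j(i+1)=\kappa_i^j\,P(0)^{-1}c_j(i)P(0)+O_j\Bigl(\sum_{l<j}\|c_l(i)\|\Bigr),\tag{6.4}$$
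with constants independent of $n$.

Use the maximum norm of the entries in the basis $e_\pm$. Conjugation by $P(0)$ multiplies the $N$-entry by $\mu^2$, and the other entries by $1$ or $\mu^{-2}$.

Let $\nu_i$ be the $N$-entry of $c_1(i)$, and put $\Pi_i=\prod_{l<i}\kappa_l\mu^2\ge2^i$. By (6.4), $\nu_i/\Pi_i=\nu_0+O(1)$. By Lemma 4 we can fix $n$ so that $\Pi_i\le|\nu_i|\le C\Pi_i$ for all $i$. The other entries of $c_1(i)$ stay bounded, since $\kappa_i\le1/3$.

For $j\ge2$, induction on $j$ and (6.4) give
$$\frac{\|c_j(i+1)\|}{\Pi_{i+1}}\le\frac13\,\frac{\|c_j(i)\|}{\Pi_i}+C_j .$$
So $c_j(i)=O_j(\Pi_i)$. ∎

**The slope.** Let $\theta$ be the slope with expansion
$$W_{m_1}Z\,W_{m_2}Z\,W_{m_3}Z\cdots .$$
Its partial quotients are twice the run lengths of this word. These are bounded, so $\theta$ is badly approximable.

Let $K_i$ be $\nu_{m_i}$ times the length at the start of the $i$-th block $W_{m_i}Z$. That length is bounded below in terms of $m_1,\dots,m_{i-1}$. So we can choose the $m_i$ successively to ensure $|K_1|\ge1$ and $|K_i|\ge i|K_{i-1}|$, whatever the later choices. By Lemma 5, the $i$-th block acts by
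$$Z_0+\bigl(K_iZ_0N+O(1)\bigr)\xi+\sum_{j\ge2}O_j(|K_i|)\,\xi^j .$$

Let $M_{l,j}$ be the coefficient of $\xi^j$ in the product of the first $l$ blocks. In each term of its expansion, at most $j$ blocks contribute a positive power of $\xi$. Since $Z_0$ has finite order, that term is at most $C_j$ times the product of the corresponding $|K_i|$. Since $\sum_{i\le l}|K_i|\sim|K_l|$, the term using the last $j$ blocks dominates the sum of all the others. Thus, for fixed $j\ge1$ and $l\to\infty$,
$$M_{l,j}=K_lK_{l-1}\cdots K_{l-j+1}\bigl((Z_0N)^jZ_0^{\,l-j}+o(1)\bigr).\tag{6.5}$$

The vector $Z_0e_-$ is not parallel to $e_-$. So $Z_0N$ has rank one and nonzero trace, and the kernel of $(Z_0N)^j$ is the line through $e_-$. Let $\mathbf e$ be the column $(1,0)$. Then $Z_0^{\,l-j}\mathbf e$ lies on that line for at most one residue of $l$ modulo 3.

**Infinitely many obstructions.** Take the datum $c(a)=Ae_1$, $c(b)=0$, where $A$ is any polynomial of degree $k\ge1$. Then $p=(1+Y)A$ has degree $k$ and $q=0$. After $l$ blocks, the value of the new pair at $x=0$ is
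$$\sum_{j\le k}(2i\sqrt3)^{-j}\,D^jp(0)\,M_{l,j}\mathbf e .$$
By (6.5), the term $j=k$ dominates along a residue class of $l$. So these values are unbounded.

Suppose the datum had bounded Birkhoff sums. At every stage, $c(a)$ and $c(b)$ would be uniformly bounded on $[w_b,0)$ and $[0,w_a)$ respectively. Both intervals have length comparable to $\ell$. So both polynomials would be bounded in the norm $\sum_{j\le k}\ell^j|D^j(\cdot)(0)|$.

The pair $(p,q)$ is obtained from them using $X$, $Y$, $(1+X)^{-1}$ and $(1+Y)^{-1}$. These operators are uniformly bounded in that norm. So $(p,q)(0)$ would be bounded, a contradiction.

Hence no nonzero $A\in x\,\mathbb C[x]$ gives a bounded coboundary. Thus (P) fails, and so do (1)–(5).

**The flow.** Let $f\in\mathcal C^\infty$ be flat at all endpoints. Multiplying $f$ by a bump function in the flow direction, we see that it is the return integral of a smooth function on $O$ supported away from the cone points.

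Suppose the last assertion of (ii) were false. Then all flat $f$ would lie in a Banach space $\delta L^\infty\oplus F$ with $\dim F<\infty$. By the closed graph theorem, this inclusion would be bounded for some $\mathcal C^m$ norm. It would then extend to the closure of the flat functions in $\mathcal C^m$, which has finite codimension. That would give (3), a contradiction. ∎

## References

- [AS] T. Alazard, C. Shao, *KAM via standard fixed point theorems*, arXiv:2312.13971.
- [BS] A. Bufetov, B. Solomyak, *A spectral cocycle for substitution systems and translation flows*, J. Anal. Math. 141 (2020).
- [F97] G. Forni, *Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus*, Ann. of Math. 146 (1997).
- [F25] G. Forni, *Finite codimension stability of invariant surfaces*, arXiv:2502.00898.
- [FMM] G. Forni, S. Marmi, C. Matheus, *Cohomological equation and local conjugacy class of Diophantine interval exchange maps*, arXiv:1712.02509.
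- [FK] K. Frączek, M. Kim, *Solving the cohomological equation for locally Hamiltonian flows, part II*, arXiv:2306.02340.
- [GGY] N. Goncharuk, I. Gorbovickis, M. Yampolsky, *Renormalization and rigidity of analytic non-linear interval exchange transformations*, arXiv:2609.14851.
- [H] M. Herman, *Simple proofs of local conjugacy theorems for diffeomorphisms of the circle with almost every rotation number*, Bol. Soc. Brasil. Mat. 16 (1985).
- [KM] D. H. Kim, S. Marmi, *Bounded type interval exchange maps*, arXiv:1307.3511.
- [MMY05] S. Marmi, P. Moussa, J.-C. Yoccoz, *The cohomological equation for Roth-type interval exchange maps*, J. Amer. Math. Soc. 18 (2005), 823–872.
- [MMY12] S. Marmi, P. Moussa, J.-C. Yoccoz, *Linearization of generalized interval exchange maps*, Ann. of Math. 176 (2012); arXiv:1003.1191.
- [MUY] S. Marmi, C. Ulcigrai, J.-C. Yoccoz, *On Roth type conditions, duality and central Birkhoff sums for i.e.m.*, arXiv:1901.09191.
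- [T] R. Treviño, *The cohomological equation and cyclic cocycles for renormalizable minimal Cantor systems*, arXiv preprint, October 2024.
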